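\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{main*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{example*}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathcal S}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Prescribed Ricci curvature on four-manifolds]{On the prescribed Ricci curvature problem for positively curved four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the equation $\Ric(g)=cT$ on closed four-manifolds without symmetry assumptions. Suppose that $T$ has positive complex sectional curvature and has no minimal two-sphere with area below a natural threshold. We show that the scalar curvature functional associated with $T$ has a global maximum, unique up to scaling, and that this maximum is a solution. In particular, every strictly $1/4$-pinched metric in dimension four is a constant multiple of a Ricci tensor.
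\end{abstract}

\maketitle

Which symmetric (0,2)-tensor fields $T$ on a closed manifold $M$ are Ricci tensors? When $T$ is positive-definite, large multiples of $T$ never are~\cite{DK84}. Following Hamilton~\cite{H84} and DeTurck~\cite{D85}, one therefore looks for a metric $g$ and a constant $c>0$ with
\begin{equation*}
\Ric(g)=cT.
\end{equation*}

The equation is locally solvable~\cite{D81}. The global existence theorems in the literature, surveyed in~\cite{BP19}, are of three main kinds. Some treat surfaces or K\"ahler metrics, where the system reduces to a scalar equation~\cite{Y78}. Others use the implicit function theorem near special metrics with parallel Ricci tensor~\cite{H84,D85,De03,De14}. The rest assume a large symmetry group, which leads to ordinary differential equations~\cite{H84,CD94,BK20} or to algebraic ones~\cite{P16,PZ21}. Our goal is a global theorem in dimension four that needs none of these structures.

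Our model is the result of Pulemotov and Ziller~\cite{PZ21} on homogeneous spaces. There, solutions are critical points of the scalar curvature $S$ under the constraint $\tr_gT=1$. The functional attains its supremum once this supremum exceeds an invariant $\alpha_{G/H}$, computed from the fibers along which metrics can degenerate. For an arbitrary metric $T$ on $M$, we extend the functional to all Riemannian metrics and set
\begin{equation*}
c_T=\sup_g\,\min_M\frac{S(g)}{\tr_gT}.
\end{equation*}
If $\Ric(g)=cT$, then $c\le c_T$. The role of the fibers is now played by minimal spheres, by which we mean non-constant harmonic maps $\Sph^2\to(M,T)$. Let $a_T$ be the infimum of their areas, and put
\begin{equation*}
\alpha_T=\frac{4\pi}{a_T}.
\end{equation*}
We also need the width $w_T$. A sweepout of $M^4$ is a smooth map $\Sph^2\times D^2\to M$ which is constant on $\Sph^2\times\{p\}$ for each $p\in\partial D^2$ and induces a map $\Sph^4\to M$ of non-zero degree. The width is the infimum, over all sweepouts, of the largest $T$-area of a slice $\Sph^2\times\{p\}$.

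\begin{main*}
Let $M$ be a closed simply connected four-manifold and $T$ a metric on $M$ with positive complex sectional curvature. Assume that $c_T\ge\alpha_T$ or that $a_T\ge w_T$. Then the supremum $c_T$ is attained at a smooth metric $g$, unique up to scaling, and $\Ric(g)=c_TT$.
\end{main*}

The curvature assumption holds, for instance, if the curvature operator is positive. Min-max theory always produces a minimal sphere of area at most $w_T$; see~\cite{MM88,CM08}. Thus existence can fail only if there is a minimal sphere strictly smaller than the width. We do not know whether this happens for any $T$ of positive complex sectional curvature, and we have not been able to remove the hypothesis. It can, however, be verified from curvature and volume bounds.

\begin{cor*}
A metric $T$ on a closed four-manifold is a constant multiple of a Ricci tensor in each of the following cases.
\begin{itemize}
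\item[(a)] The sectional curvature satisfies $1\le\sec<4$.
\item[(b)] The complex sectional curvature is positive, $\sec\ge1$, and the volume of the universal cover is at least $\frac13\vol(\Sph^4)$.
\item[(c)] The complex sectional curvature is positive and $4\max\sec\le\min S$.
\end{itemize}
\end{cor*}

Case (b) involves no upper curvature bound, and case (c) includes arbitrarily long and thin spheres. Note that the uniqueness statement in the theorem does not cover possible solutions with $c<c_T$.

\smallskip

Let us describe the proof. We solve $\Ric(g)+g=cT$ for large $c$ and decrease $c$ until $g$ shrinks to a point. The rescaled limit is the desired metric. In K\"ahler geometry this path was studied by Rubinstein~\cite{R08} and La~Nave--Tian~\cite{LT16}. The main difficulty is that the equation gives no direct control of the Weyl tensor. To overcome it, we use a curvature endomorphism $H$ of the bundle of spinor-valued vectors and call $g$ admissible if $H\ge0$. This condition bounds the full curvature by the Ricci curvature. Our key observation is that it is preserved along the path, because of an exact cancellation of gradient terms in dimension four.

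A twisted Dirac operator then shows that admissible solutions are global maxima. This argument follows Llarull~\cite{Ll98}, Goette--Semmelmann~\cite{GS02} and Listing~\cite{Li10}; see also Bettiol--Goodman~\cite{BG22}. For compactness, we rule out collapse with an inequality of Serre~\cite{Se18} and analyze tangent cones. Earlier compactness results for such systems~\cite{Xu11} require additional a priori bounds. We show that, in our setting, every singularity comes from a minimal sphere of $T$-area less than $4\pi/c$.

\smallskip

Section~\ref{prelim} contains the algebra of $H$, and Section~\ref{sec_max} the maximum principle. In Section~\ref{sec_comp} we prove the comparison results and deform solutions. Section~\ref{sec_cpt} is devoted to compactness. We prove the theorem in Section~\ref{sec_glob} and the corollary in Section~\ref{sec_ex}.

\section{Preliminaries}\label{prelim}

We work in orthonormal frames and sum over repeated indices. For an algebraic curvature tensor $R$ on $\R^4$, the component $R_{ijij}$ is a sectional curvature and $\rho_{ik}=R_{ijkj}$ is the Ricci tensor. For a symmetric form $\theta$, set $(\theta\wedge\theta)_{ijkl}=\theta_{ik}\theta_{jl}-\theta_{il}\theta_{jk}$, and let $I=g\wedge g$. We say that $R$ has non-negative complex sectional curvature if $R(z,w,\bar z,\bar w)\ge0$ for all complex vectors $z,w$. This property does not refer to a metric, is preserved under pull-back by linear maps, and holds if the curvature operator is non-negative. A metric $\theta$ on a closed manifold has positive complex sectional curvature if $R^\theta-\delta\,\theta\wedge\theta$ has this property for some $\delta>0$.

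Let $\Sp=\Sp^+\oplus\Sp^-$ be the space of spinors, with the real part of its Hermitian product. We take the Clifford matrices $\gamma_i$ to be Hermitian, with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$. Elements of $V=\R^4\otimes\Sp$ are written $Y=(Y^i)$. We have the orthogonal splitting $V=V_0\oplus V_1$, where
\[
V_0=\{(\gamma_i\psi)\mid\psi\in\Sp\}\qquad\text{and}\qquad V_1=\{Y\mid\gamma_iY^i=0\}.
\]
The projection onto $V_1$ is $\Pi_{ij}=\delta_{ij}-\frac14\gamma_i\gamma_j$. Define a self-adjoint operator $H=H[R]$ on $V$ by
\begin{equation}\label{defH}
H_{ij}=R_{ikjl}\gamma_l\gamma_k=\rho_{ij}-\Omega_{ij},\qquad\Omega_{ij}=\tfrac12R_{ijkl}\gamma_k\gamma_l.
\end{equation}
On a manifold, $\frac12\Omega$ is the curvature of the spinor bundle. The first Bianchi identity gives $HV_0=0$, and $H[I]=4\Pi$. In dimension four $\gamma_k\gamma_p\gamma_q\gamma_k=0$ for $p\ne q$, and hence
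\begin{equation}\label{four}
\gamma_kH\gamma_k=4\rho\qquad\text{and}\qquad\gamma_k\Pi\gamma_k=3.
\end{equation}
Let $m$ be the smallest eigenvalue of $H$ on $V_1$. We call $R$, or a metric with curvature $R$, \emph{admissible} if $m\ge0$ and \emph{strictly admissible} if $m>0$.

Evaluating $H$ on elements $v\otimes\psi$ and using the Cauchy--Schwarz inequality, we find that an admissible tensor satisfies
\begin{equation}\label{bounds}
\rho\ge\tfrac34m\,g\qquad\text{and}\qquad\|\Omega(v,w)\|^2\le\rho(v,v)\rho(w,w)-\rho(v,w)^2,
\end{equation}
where $\|\cdot\|$ is the operator norm. In particular, $|R|\le C\tr\rho$, and $\rho(v,v)=0$ implies $R(v,\cdot,\cdot,\cdot)=0$.

\begin{lem}\label{pic}
If $R$ has non-negative complex sectional curvature, then $R$ is admissible.
\end{lem}

\begin{proof}
Let $Y\in V_1$. We may assume that $Y^i\in\Sp^+$. For a unit $\psi\in\Sp^-$, the spinors $\gamma_j\psi$ form a real orthonormal basis of $\Sp^+$, so $Y^i=y^i_j\gamma_j\psi$ for a real matrix $y$. The condition $\gamma_iY^i=0$ kills one of the two three-dimensional components of the skew part of $y$. The other one depends linearly on $\psi\in\Sp^-\simeq\R^4$ and thus vanishes for a suitable $\psi$. After changing the basis, $Y^i=y_i\gamma_i\psi$ (no sum) with $y_1\ge\dots\ge y_4$.

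Put $y_{ij}=y_i-y_j$ and $K_{ij}=R_{ijij}$. We have $\la\gamma_i\psi,\Omega_{ij}\gamma_j\psi\ra=K_{ij}+\epsilon R_{ijkl}$ (no sum), where $(i,j,k,l)$ is an even permutation and $\epsilon$ is a fixed sign. Since $HV_0=0$, the first Bianchi identity yields
\[
\la HY,Y\ra=\sum_{i<j}y_{ij}^2(K_{ij}+\epsilon R_{ijkl})=\sum_{i<j}y_{ij}^2K_{ij}-2\epsilon y_{14}y_{23}R_{1234}+2\epsilon y_{12}y_{34}R_{1423}.
\]
By Ptolemy's identity $y_{13}y_{24}=y_{14}y_{23}+y_{12}y_{34}$, there is $t\in[0,1]$ with $ty_{13}y_{24}=y_{14}y_{23}$ and $(1-t)y_{13}y_{24}=y_{12}y_{34}$. The hypothesis, applied to vectors $z=x_1e_1+ix_2e_2$ and $w=x_3e_3\pm ix_4e_4$, gives
\[
t(y_{13}^2K_{13}+y_{24}^2K_{24})+y_{14}^2K_{14}+y_{23}^2K_{23}\ge2y_{14}y_{23}|R_{1234}|.
\]
Exchanging the indices 2 and 4 gives
\[
(1-t)(y_{13}^2K_{13}+y_{24}^2K_{24})+y_{12}^2K_{12}+y_{34}^2K_{34}\ge2y_{12}y_{34}|R_{1423}|.
\]
The sum of these inequalities shows that $\la HY,Y\ra\ge0$.
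\end{proof}

Let $\theta\ge0$ be diagonal with entries $\theta_1\ge\dots\ge\theta_4$, and write $Y^i=\gamma_i\psi_i$ (no sum). Then $Y\in V_1$ means $\sum\psi_i=0$, and for such $Y$,
\begin{equation}\label{Theta}
\Theta(Y):=\la H[\theta\wedge\theta]Y,Y\ra=\sum_{i<j}\theta_i\theta_j|\psi_i-\psi_j|^2\ge\theta_1\theta_4|Y|^2.
\end{equation}
If $\theta$ has rank three and kernel $\R\nu$, then $\Theta(Y)=0$ exactly when $Y=\Pi(\nu\otimes\psi)$ for some $\psi$.

We now turn to the reaction term of our equation. Set $N(R)=\rho*R-Q(R)$, where
\begin{align*}
(\rho*R)_{ijkl}&=\rho_{ip}R_{pjkl}+\rho_{jp}R_{ipkl}+\rho_{kp}R_{ijpl}+\rho_{lp}R_{ijkp},\\
Q(R)_{ijkl}&=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.
\end{align*}

\begin{lem}\label{react}
If $Y\in V_1$ is a unit vector with $HY=mY$, then $\la H[N(R)]Y,Y\ra\le\frac32m^2$.
\end{lem}

\begin{proof}
One checks that $Q(R+tI)=Q(R)+t\rho*I+6t^2I$, and therefore $N(R+tI)=N(R)+12tR+6t^2I$. Subtracting $\frac m4I$ from $R$, we may thus assume that $H\ge0$ and $HY=0$. We may also restrict everything to $\R^4\otimes\Sp^+$.

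On $\Sp^+$ we have $\gamma_k\gamma_l=\delta_{kl}+(J_a)_{kl}q_a$, $a=1,2,3$, where the skew matrices $J_a$ and the operators $q_a$ both satisfy the quaternion relations. The projection onto $V_0$ is $P=\frac14(1+J_aq_a)$. Moreover, $q_a=-J_a$ on $V_0$, and $V_1$ is the orthogonal sum of the spaces $J_aV_0$. Write
\[
(F_a)_{ij}=\tfrac12R_{ijkl}(J_a)_{kl},\qquad F_a=A_{ab}J_b+B_a,\qquad s=\tr A,
\]
where $A$ is symmetric and the skew matrices $B_a$ commute with every $J_b$. Then $\Omega=F_aq_a$ and $\rho=-F_aJ_a=s-B_aJ_a$.

The Ricci contraction of $N(R)$ is $2\rho^2$. Using $\rho J_b+J_b\rho=2sJ_b+2B_b$, we obtain
\begin{align*}
\tfrac12(\rho*R)_{ijkl}\gamma_k\gamma_l&=(\rho\Omega+\Omega\rho)_{ij}+R_{ijkl}(sJ_b+B_b)_{kl}\,q_b,\\
\tfrac12Q(R)_{ijkl}\gamma_k\gamma_l&=R_{ijkl}(F_b)_{kl}\,q_b+[\Omega_{ip},\Omega_{pj}].
\end{align*}
The commutator equals $(2\Omega^2+2F_aF_a)_{ij}$. Consequently,
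\[
H[N(R)]=2\rho^2-\rho\Omega-\Omega\rho+2\Omega^2+2F_aF_a+2A_{ab}F_aq_b-2s\Omega.
\]
We compare this with the tensor
\[
\hat R_{ijkl}=(\rho\wedge\rho)_{ijkl}+(F_a)_{ik}(F_a)_{jl}-(F_a)_{il}(F_a)_{jk}+2(F_a)_{ij}(F_a)_{kl}.
\]
Identify $\Sp^+$ with the quaternions so that the $q_a$ act by left multiplication. The map $v\mapsto H^{1/2}(v\otimes1)$ sends $\R^4$ to $\R^4\otimes\Sp^+\simeq\mathbb H^4$. It pulls back the inner product to $\rho$ and the K\"ahler forms of the right multiplications to $F_a$. Hence $\hat R$ is a pull-back of the curvature tensor of $\mathbb{HP}^4$, whose curvature operator is non-negative. By Lemma~\ref{pic}, $H[\hat R]\ge0$. Formula~\eqref{defH} gives
\[
H[\hat R]=4s\rho-4\rho P\rho-4A_{ab}F_aq_b-4F_aF_a+4F_aPF_a.
\]
Put $\eta=\rho Y=\Omega Y$. Adding the two expressions,
\[
\la(2H[N(R)]+H[\hat R])Y,Y\ra=4|\Pi\eta|^2-4\sum_a|PF_aY|^2.
\]
Write $Y=J_by_b$ with $y_b\in V_0$. Then $PF_aY=-A_{ab}y_b$. Also, $2\eta=F_a(q_a-J_a)Y=2F_ay_a$, so $\Pi\eta=J_bA_{ab}y_a$. The right-hand side above therefore vanishes, and the lemma follows.
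\end{proof}

\section{The maximum principle}\label{sec_max}

Let $\theta$ be a metric such that $R^\theta-\delta\,\theta\wedge\theta$ has non-negative complex sectional curvature, with $\delta>0$. We study solutions of
\begin{equation}\label{eq}
\Ric(g)+\kappa g=\theta,
\end{equation}
where $\kappa\ge0$ is a constant. Frames, norms and the Laplacian $\Delta=\nabla_k\nabla_k$ refer to $g$. Set
\[
\tau=\tr_g\theta,\qquad\mu=m+\tfrac43\kappa,\qquad\Gamma=\nabla^\theta-\nabla^g.
\]
If $g$ is admissible, then $\theta\ge\frac34\mu g$ by~\eqref{bounds}. Thus~\eqref{Theta} gives $\Theta(Y)\ge\frac3{16}\tau\mu|Y|^2$ on $V_1$.

We have $2\theta(\Gamma_{ij},e_k)=\nabla_i\theta_{jk}+\nabla_j\theta_{ik}-\nabla_k\theta_{ij}$. The contracted Bianchi identity therefore says that $\Gamma_{ii}=0$, i.e., the identity map $\varphi\colon(M,g)\to(M,\theta)$ is harmonic, as observed in~\cite{H84,DK84}. For $Y\in V$, define
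\[
W^p=\Gamma^p_{jk}\gamma_kY^j\qquad\text{and}\qquad\zeta_k=\la\gamma_kY,W\ra.
\]
If $Y$ is a unit vector, then the $\gamma_kY$ are orthonormal, and so $|\zeta|\le|W|$.

\begin{prop}\label{mp}
An admissible solution of~\eqref{eq} on an open set is strictly admissible. The function $v=\log\mu$ is locally semiconcave, and almost everywhere
\begin{align}
\Delta v&\le-\tfrac13|\nabla v|^2+\tfrac32\mu-\tfrac3{16}\delta\tau,\label{coarse}\\
\Delta v&\le|\zeta|^2-\tfrac32|W|^2+\tfrac32\mu-\delta\,\Theta(Y)/\mu,\label{sharp}
\end{align}
where $Y\in V_1$ is any unit vector with $HY=mY$.
\end{prop}

The distributional Laplacian of a semiconcave function is at most its pointwise Laplacian, so we may integrate these inequalities against non-negative test functions.

\begin{proof}
Every metric satisfies the identity of~\cite[Section~7]{H82},
\begin{align*}
\Delta R_{ijkl}+Q(R)_{ijkl}={}&\nabla_i(\nabla_k\rho_{jl}-\nabla_l\rho_{jk})-\nabla_j(\nabla_k\rho_{il}-\nabla_l\rho_{ik})\\
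&+\rho_{ip}R_{pjkl}+\rho_{jp}R_{ipkl}.
\end{align*}
Substitute $\nabla_k\rho_{jl}-\nabla_l\rho_{jk}=\theta(\Gamma_{jk},e_l)-\theta(\Gamma_{jl},e_k)$. The derivatives of $\Gamma=\nabla d\varphi$ then occur only in commutators, which contribute $-2R^\theta_{ijkl}+\theta_{kp}R_{ijpl}+\theta_{lp}R_{ijkp}$. We obtain
\[
\Delta R=N(R)+2\kappa R-2R^\theta-2G,\qquad G_{ijkl}=\theta(\Gamma_{ik},\Gamma_{jl})-\theta(\Gamma_{il},\Gamma_{jk}).
\]
Since $\Gamma$ is trace-free, $\la H[G]Y,Y\ra=-\theta(W,W)$, where $\theta$ acts on the vector index. Lemmas~\ref{pic} and~\ref{react} now give, for a unit eigenvector $Y$ at a point $x$,
\begin{equation}\label{second}
\la(\Delta H)Y,Y\ra\le2\theta(W,W)+\tfrac32m\mu-\delta\,\Theta(Y).
\end{equation}
The second Bianchi identity gives $\gamma_k\nabla_k\Omega_{ij}=(\nabla_i\rho_{jl}-\nabla_j\rho_{il})\gamma_l$. Hence
\begin{equation}\label{first}
\gamma_k(\nabla_kH)Y=2\theta W.
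\end{equation}

The subbundle $V_1$ is parallel. Extend $Y$ to a local section of it with $\nabla_kY=-\frac12\Pi\gamma_kW$ at $x$, and let $f=\la HY,Y\ra/|Y|^2$. Then $f\ge m$, with equality at $x$. At this point,
\begin{align*}
\Delta f={}&\la(\Delta H)Y,Y\ra+4\la(\nabla_kH)Y,\nabla_kY\ra\\
&+2\la(H-m\Pi)\nabla_kY,\nabla_kY\ra+2\la\zeta,\nabla f\ra.
\end{align*}
The second term equals $-4\theta(W,W)$ by~\eqref{first}. The third equals $2\rho(W,W)-\frac32m|W|^2$ by~\eqref{four}. Combining this with~\eqref{second} and $\rho=\theta-\kappa g$, we see that the terms $\theta(W,W)$ cancel:
\begin{equation}\label{barrier}
\Delta f\le2\la\zeta,\nabla f\ra-\tfrac32\mu|W|^2+\tfrac32m\mu-\delta\,\Theta(Y).
\end{equation}
If $m(x)=0$, then $f$ has a local minimum at $x$. This contradicts~\eqref{barrier}, since $\Theta(Y)>0$. Thus $m>0$.

The smallest eigenvalue of a smooth self-adjoint endomorphism is locally semiconcave, hence twice differentiable almost everywhere. At such points $\nabla m=\nabla f$ and $\Delta m\le\Delta f$, so
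\[
\Delta v\le-|\nabla v|^2+2\la\zeta,\nabla v\ra-\tfrac32|W|^2+\tfrac32\mu-\delta\,\Theta(Y)/\mu.
\]
Completing the square in $|W|$ gives~\eqref{coarse}, and completing it in $\nabla v$ gives~\eqref{sharp}.
\end{proof}

\section{Comparison and deformation}\label{sec_comp}

From now on, $M$ is a closed simply connected four-manifold which carries a metric of positive complex sectional curvature. By~\cite{MM88}, it is a homotopy sphere. In particular, it is spin and $c_2(\Sp^+)\ne0$.

\begin{prop}\label{dirac}
Let $g$ be admissible and $h$ any metric on $M$. Then the lowest eigenvalue of $-4\Delta_h+S(h)-\tr_h\Ric(g)$ is non-positive. If $g$ is strictly admissible and $S(h)\ge\tr_h\Ric(g)$, then $h$ is a constant multiple of $g$.
\end{prop}

\begin{proof}
The Dirac operator of $h$ twisted by $(\Sp^+_g)^*$ has index $\pm c_2(\Sp^+)\neq0$. Hence there is a non-zero harmonic section $\Psi$ of $\mathrm{Hom}(\Sp_g^+,\Sp_h)$. At a given point, choose a $g$-orthonormal basis $e_j$ and numbers $b_j>0$ such that $f_j=b_je_j$ is $h$-orthonormal. Let $\hat\gamma_j$ be Clifford multiplication by $f_j$ on $\Sp_h$. The Lichnerowicz formula reads
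\[
0=\int\Big(4|\nabla\Psi|^2+S(h)|\Psi|^2+\tr\big(\Psi^*\hat\gamma_k\hat\gamma_l\Psi\,\Omega(f_k,f_l)\big)\Big)dv_h.
\]
Set $Y^j=b_j\Psi^*\hat\gamma_j$ (no sum), and regard the columns of $Y$ as elements of $V$. By~\eqref{defH}, the last term equals $\la HY,Y\ra-\tr_h\Ric(g)|\Psi|^2$. Since $|\gamma_jY^j|\le\sum b_j|\Psi|$, we conclude that
\[
0\ge\int\Big(4|\nabla\Psi|^2+\Big(S(h)-\tr_h\Ric(g)+\frac m4\sum_{i<j}(b_i-b_j)^2\Big)|\Psi|^2\Big)dv_h.
\]
Kato's inequality gives the first claim. Under the assumptions of the second, $\Psi$ is parallel, $h=u^2g$ for some function $u>0$, and $S(h)=u^{-2}S(g)$. The last equation means $\Delta u=0$.
\end{proof}

\begin{prop}\label{lower}
If $g$ is admissible and $\Ric(g)\le cT$, then $c\ge c_T$ and $c\ge4\pi/w_T$.
\end{prop}

\begin{proof}
The first inequality follows from Proposition~\ref{dirac}. For the second, we use jumping lines in the spirit of~\cite{AJ78}. Suppose that all slices of a sweepout $\Phi$ have area less than $4\pi/c$. The connection makes the restriction $E_p$ of $\Phi^*\Sp_g^+$ to $\Sph^2\times\{p\}$ a holomorphic bundle of degree zero. By~\eqref{bounds}, the norm of its curvature has integral less than $2\pi$. Thus $E_p$ has no line subbundle of positive degree, and it is trivial by Grothendieck's theorem.

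The spaces $H^0(E_p)$ therefore form a rank-two bundle over $D^2$. A frame of this bundle trivializes $\Phi^*\Sp_g^+$ and is constant along the boundary slices. Hence the pull-back of $\Sp^+_g$ to $\Sph^4$ is trivial. This is impossible, since $\Phi$ has non-zero degree.
\end{proof}

\begin{prop}\label{open}
Let $g$ be a strictly admissible solution of $\Ric(g)+g=\theta$. Then the same equation has a strictly admissible solution for every smooth tensor sufficiently close to $\theta$.
\end{prop}

\begin{proof}
We use DeTurck's gauge, as in~\cite{D85,De14}. Let $\beta_g=\dv_g-\frac12d\tr_g$, define a one-form $\omega$ by $\theta(\omega^\sharp,\cdot)=\beta_g\theta$, and put
\[
\mathcal P(g,\theta)=\Ric(g)+g-\theta+\mathrm{Sym}\nabla\omega.
\]
The linearization in $g$ has principal part $-\frac12\Delta$ and hence index zero. Furthermore, $2\beta_g\mathcal P=(\Delta+\Ric(g)-2\theta)\omega$, and this operator is negative-definite near the given solution. So nearby zeros of $\mathcal P$ have $\omega=0$. For the same reason, every $k$ in the kernel of the linearization satisfies $d\Ric_g(k)+k=0$. By the implicit function theorem and elliptic regularity, it suffices to show that such a $k$ vanishes.

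The metric $g$ is a critical point of both
\[
\mathcal A_0(h)=\int(S(h)-\tr_h\Ric(g))\,dv_h\quad\text{and}\quad\mathcal A(h)=\mathcal A_0(h)-\int(\tr_hg-2)\,dv_h.
\]
The Euler--Lagrange equation of $\mathcal A$ is equivalent to $\Ric(h)+h=\theta$. Let $\mathcal Q_0(l)$ and $\mathcal Q(l)$ be the coefficients of $t^2$ in $\mathcal A_0(g+tl)$ and $\mathcal A(g+tl)$. Then $k$ lies in the null space of $\mathcal Q$. If $l^\circ$ denotes the trace-free part and $u=\tr l$, we have
\[
\mathcal Q(l)=\mathcal Q_0(l)-\int\big(\tfrac12|l^\circ|^2-\tfrac18u^2\big)\qquad\text{and}\qquad\mathcal Q(fg)=\int\big(\tfrac32|\nabla f|^2+2f^2\big).
\]
Choose $f$ so that $l=k+fg$ satisfies $\int u=0$ and $\frac34\Delta u=\dv\dv k^\circ$. For $h=g+tl$, the function $S(h)-\tr_h\Ric(g)$ is then $O(t^2)$. Proposition~\ref{dirac} implies that $\mathcal Q_0(l)\le0$. Next, write $u=\Delta p$. Since $\Ric(g)\ge0$, Bochner's formula gives
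\[
\tfrac34\|u\|^2=\int\la k^\circ,\nabla^2p\ra\le\tfrac{\sqrt3}2\|k^\circ\|\,\|u\|
\]
in $L^2$. Thus $\|u\|^2\le\frac43\|k^\circ\|^2$, and $0\le\mathcal Q(fg)=\mathcal Q(l)\le-\frac13\|k^\circ\|^2$. It follows that $k^\circ$, $f$ and $u$ all vanish, and so does $k$.
\end{proof}

\section{Compactness}\label{sec_cpt}

The purpose of this section is to prove the following result.

\begin{prop}\label{compact}
Let the metrics $\theta_j$ converge smoothly to a metric $\theta$ with positive complex sectional curvature and $a_\theta\ge4\pi$. Let $g_j$ be admissible solutions of $\Ric(g_j)+\kappa_jg_j=\theta_j$ with $\kappa_j\ge0$, scaled so that $\min\mu=1$. Then a subsequence of $(g_j,\kappa_j)$ converges smoothly.
\end{prop}

Below, $C$ denotes positive constants independent of $j$, and we pass to subsequences freely. Since $\theta_j\ge\frac34g_j$, the diameters of the $g_j$ are bounded. Also, $\Ric(g_j)\ge0$ and $\kappa_j\le1$.

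\begin{lem}\label{vol}
The volumes $\vol(g_j)$ are bounded away from zero.
\end{lem}

\begin{proof}
We omit the index $j$ and write $\mathsf V=\vol(g)$. By~\eqref{coarse}, the function $u=\min\{\mu^{1/3},2\}$ satisfies $\Delta u\le8$. Let $\mu(x)=1$. The Li--Yau lower bound for the heat kernel~\cite{LY86} shows that the average of $u-1$ over $B(x,r)$ is at most $Cr^2$. Fixing a small $r$ and using the Bishop--Gromov inequality, we obtain $\vol\{\mu\le8\}\ge\mathsf V/C$.

Next, integrate~\eqref{coarse} against $\eta=\mu^{-1}$. This gives $\int\eta(|\nabla v|^2+\tau)\,dv_g\le C\mathsf V$. Take a finite atlas with a subordinate partition of unity, and for each cut-off function $\chi$ consider the matrix $\mathsf A^{ik}=\chi\eta\sqrt{\det g}\,g^{ik}$ in the corresponding chart. The harmonic map equation expresses $\partial_i(\sqrt{\det g}\,g^{ik})$ through the Christoffel symbols of $\theta$, and hence
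\[
\int|\mathrm{Div}\,\mathsf A|\,dx\le C\int\eta\big(\tau+|\nabla v|\sqrt\tau\big)\,dv_g\le C\mathsf V.
\]
Serre's inequality~\cite[Section~2.2]{Se18} states that a compactly supported positive-semidefinite symmetric matrix field on $\R^4$ satisfies
\[
\int(\det\mathsf A)^{1/3}dx\le C\Big(\int|\mathrm{Div}\,\mathsf A|\,dx\Big)^{4/3}.
\]
Here $\det\mathsf A=\chi^4\eta^4\det g$ and $\det g\le C$. Therefore $\mathsf V/C\le\int\eta^{4/3}dv_g\le C\mathsf V^{4/3}$.
\end{proof}

By a \emph{limit} we mean a pointed Gromov--Hausdorff limit of $(M,r_j^{-2}g_j,x_j)$ with $r_j\le1$. A \emph{limit cone} is a limit with $r_j\to0$ which is a metric cone. All limits are non-collapsed, and we use the following facts from~\cite{CC97}. Volumes converge. Tangent cones of limits, and cones at infinity of non-compact limits, are limit cones. A tangent cone of $\R^k\times C(N)$ at a point outside $\R^k\times\{0\}$ splits off $\R^{k+1}$. The half-space does not occur.

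Wherever $\tau$ is bounded after rescaling, so is the curvature, by~\eqref{bounds}. In harmonic coordinates, \eqref{eq} and the harmonic map equation form an elliptic system. The metrics and the identity maps to $(M,\theta_j)$ thus converge smoothly on such regions. We obtain an admissible metric $g$ and a harmonic map $\varphi$ to $(M,\theta)$ with
\[
\Ric(g)+\kappa g=\varphi^*\theta,
\]
where $\kappa=0$ if $r_j\to0$.

Anderson's argument~\cite{An90} shows that $\tau(x)\le Cr^{-2}$ whenever $B(x,r)$ has almost Euclidean volume. Indeed, otherwise point-picking produces a smooth complete limit with $\kappa=0$, with Euclidean volume ratio one, and with $\tau=1$ at some point. Such a limit is flat, which is absurd. Consequently, the convergence is smooth near every \emph{regular} point, i.e., a point with tangent cone $\R^4$. On the regular part of a limit cone, the Ricci curvature vanishes on the radial field $\nu=\partial_r$, and so $d\varphi(\nu)=0$.

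\begin{lem}\label{line}
A limit cone that splits off a line is $\R^4$. Hence every limit cone has a smooth link.
\end{lem}

\begin{proof}
Otherwise, take a limit cone $\R^k\times C(N)\ne\R^4$ with $k\ge1$ maximal. Then $k\le2$ and $N$ is a smooth closed manifold.

If $k=2$, then $N$ is a circle of length less than $2\pi$, and $\varphi$ is constant. A loop around the axis is approximated by loops in $M$ whose $\theta_j$-lengths tend to zero. These bound discs of $\theta_j$-area tending to zero. By~\eqref{bounds}, their $g_j$-holonomy tends to the identity. But the holonomy of the limiting loop is a non-trivial rotation.

If $k=1$, then $N$ is a surface with Gauss curvature $K\ge1$. It is a sphere, since $M$ is orientable. The map $\varphi$ factors through a harmonic map on $N$ with $\varphi^*\theta=(K-1)g_N$. Its area is $4\pi-\vol(N)<a_\theta$, so it is constant. Thus $K=1$ and the cone is $\R^4$, a contradiction.
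\end{proof}

The link $N$ of a limit cone is now a closed three-manifold with a harmonic map $\varphi$ such that $\Ric_N=2g+\varphi^*\theta$. By the remark after~\eqref{bounds}, at a point where $\rk d\varphi\le2$ the curvature of the cone is that of a surface times $\R^2$. So the two largest eigenvalues of $\varphi^*\theta$ agree there.

\begin{lem}\label{uc}
Either $\rk d\varphi=3$ almost everywhere on $N$, or $\rk d\varphi\le2$ everywhere.
\end{lem}

\begin{proof}
We may assume that $\varphi$ is not constant. The form $d\varphi$ lies in the kernel of a twisted operator $d+d^*$, so its zero set has Hausdorff dimension at most one~\cite{Ba97}. The complement $N^*$ is connected and has full measure.

Near a point of $N^*$ where the rank is two, the smallest eigenvalue of $\vartheta=\varphi^*\theta$ is simple. Let $\xi$ be a unit eigenvector field and $U=d\varphi(\xi)$. Then
\[
\vartheta=\lambda(g-\xi\otimes\xi)+|U|^2\xi\otimes\xi+h,
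\]
where $\lambda>0$ and $h$ is a trace-free form on $\xi^\perp$. The rank is two exactly where $U$ and $h$ both vanish. Let $\OO$ stand for terms bounded by a constant times $|U|+|\nabla U|+|h|+|\nabla h|$. We claim that $\Delta U=\OO$ and $\Delta h=\OO$.

Choose a complex null field $n\perp\xi$ with $\la n,\bar n\ra=1$, and extend all tensors complex-bilinearly. We have $\mathcal L_\xi\vartheta=2\,\mathrm{Sym}\la\nabla U,d\varphi\ra=\OO$, which gives $\la\nabla_n\xi,n\ra=\OO$. The identity $\dv\vartheta=\frac12d\tr\vartheta$ gives $\nabla_\xi\xi=\OO$. Thus $\nabla_n\xi=zn+\OO$ for some complex function $z$. The trace-free tensor $B=\nabla d\varphi$ satisfies $B(\xi,\cdot)=\nabla U-d\varphi(\nabla\xi)$, and hence
\[
B(\xi,\xi)=\OO,\qquad B(n,\bar n)=\OO,\qquad B(\xi,n)=-z\,d\varphi(n)+\OO.
\]
Bochner's formula $(\Delta d\varphi)(X)=d\varphi(\Ric_NX)-R^\theta(d\varphi X,d\varphi e_k)d\varphi e_k$ now shows that
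\[
\Delta U=(\Delta d\varphi)(\xi)+2B(e_k,\nabla_k\xi)+d\varphi(\Delta\xi)\in d\varphi(\xi^\perp)+\OO.
\]
Since $U$ is orthogonal to the subbundle $d\varphi(\xi^\perp)$, the component of $\Delta U$ in it is $\OO$ as well. Similarly,
\[
\tfrac12(\Delta\vartheta)(n,n)=\la B(\xi,n),B(\xi,n)\ra+2\la B(n,n),B(\bar n,n)\ra+\la(\Delta d\varphi)(n),d\varphi(n)\ra=\OO,
\]
because $\vartheta(n,n)=h(n,n)$. On the other hand,
\[
(\Delta\vartheta)(n,n)=(\Delta h)(n,n)-2\lambda\sum_k\la\nabla_k\xi,n\ra^2+\OO=(\Delta h)(n,n)+\OO.
\]
The remaining components of $\Delta h$ are $\OO$, since $h$ is a section of a subbundle. This proves the claim.

By Aronszajn's theorem~\cite{Ar57}, the pair $(U,h)$ vanishes near any point where it vanishes to infinite order. If the rank-two set has positive measure, this applies at a density point. The interior of the rank-two set is then non-empty and closed in $N^*$, so it is all of $N^*$.
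\end{proof}

\begin{lem}\label{rank}
On a limit cone other than $\R^4$, we have $\rk d\varphi=3$ almost everywhere.
\end{lem}

\begin{proof}
If not, then $\rk d\varphi\le2$ on $N$, and $\varphi(N)$ has zero three-dimensional Hausdorff measure. The link is approximated by embedded hypersurfaces $N_j\subset M$, whose $\theta$-volumes tend to zero. They bound domains $D_j\ni x_j$ of $g_j$-diameter $O(r_j)$. By Lemma~\ref{vol} and $\theta_j\ge\frac34g_j$, the $\theta$-volume of $M\setminus D_j$ is bounded below. The isoperimetric inequality on $(M,\theta)$ gives $\vol_\theta(D_j)\to0$. Since $N_j\to\varphi(N)$, the domains $D_j$ lie in shrinking $\theta$-neighborhoods of $\varphi(N)$.

The vertex is singular, so $r_j^2\max_{D_j}\tau\to\infty$, and the maximum points approach the vertex. Rescaling at these points, we obtain a smooth complete non-compact limit $Z$. Its harmonic map $\varphi$ is non-constant and takes values in $\varphi(N)$, so it has rank at most two. By unique continuation, $d\varphi\ne0$ on a dense open set. On this set $\ker d\varphi$ is the nullity distribution of the curvature and has dimension two. Its leaves are totally geodesic and complete~\cite{Ma72}.

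Let $p$ be a point of this set far from the base point. For $X\in\ker d\varphi_p$, let $C_X$ be the endomorphism $w\mapsto(\nabla_wX)^\perp$ of $(\ker d\varphi_p)^\perp$. It depends linearly on $X$, so there is a unit $X$ for which $C_X$ is symmetric. Vary the geodesic $\exp(tX)$ through geodesics in the leaves. In a parallel frame, we get $d\varphi((1+tC_X)w)=d\varphi(w)$ for all $t\in\R$. Hence $C_X$ has no non-zero real eigenvalue, i.e., $C_X=0$. It follows that $\tau$ is a positive constant along this geodesic.

By Lemma~\ref{line}, large annuli in $Z$ are smoothly close, after rescaling, to annuli in cones. Thus $\tau\to0$ at infinity, and the geodesic is bounded. Let $\ell$ be the supremum of the distance $r$ to the base point along it. This number is large. Consider a segment of length $\ell$ centered at a point with $r\ge0.99\,\ell$. Along geodesics in a cone, $(r^2)''=2$. So $r>\ell$ at one end of the segment, a contradiction.
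\end{proof}

\begin{proof}[Proof of Proposition~\ref{compact}]
Let $X$ be the limit of $(M,g_j)$. If all its points are regular, then $\tau$ is uniformly bounded. In this case $g_j$ is uniformly equivalent to $\theta$, and the elliptic estimates above give smooth convergence on $M$.

Suppose that $x\in X$ is singular, and let $r$ be the distance to $x$. By Lemma~\ref{line}, a punctured neighborhood of $x$ is regular. There $\mu\ge1$ and $\varphi$ is a local diffeomorphism, so Proposition~\ref{mp} applies to $g$ and $\varphi^*\theta$. Denote by $f(t)$ the average of $\log(r^2\mu)$ over $A_t=\{t<r<2t\}$. Since $\mu=0$ on every tangent cone, $f(t)\to-\infty$ as $t\to0$. Hence there exist $t_i\to0$ with
\begin{equation}\label{decay}
f(t_i)\le f(2t_i).
\end{equation}
The metrics $t_i^{-2}g$ converge, smoothly away from the vertex, to a limit cone $C(N)\ne\R^4$. Let $v_i=\log\mu_i$ be the corresponding functions. Note that $\mu_i\to0$ locally uniformly. By~\eqref{coarse},
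\[
\int\chi^2|\nabla v_i|^2\le36\int|\nabla\chi|^2+9\int\chi^2\mu_i
\]
for every cut-off function $\chi$. After subtracting constants, the $v_i$ converge weakly in $W^{1,2}_{\mathrm{loc}}$ to a function $v$ with $\int_{A_t}|\nabla v|^2\le Ct^2$ for all $t>0$.

Fix a point of the cone where $\rk d\varphi=3$. We estimate the upper limit of the right-hand side of~\eqref{sharp} there. Along a subsequence on which this side is bounded below, both $W$ and $\Theta(Y)/\mu_i$ are bounded. So we may assume that $Y$ and $W$ converge, and the limit satisfies $\Theta(Y)=0$. As noted after~\eqref{Theta}, this means that $Y=\Pi(\nu\otimes\psi)$, with $|\psi|^2=\frac43$. On the cone, $\nabla d\varphi(\nu,\cdot)=-r^{-1}d\varphi$. Since $\nabla d\varphi$ is symmetric and trace-free, the definition of $W$ gives
\[
W^k=-r^{-1}\gamma_k\psi+\nu^k\sigma
\]
for some spinor $\sigma$. Write $\gamma_\nu=\nu^k\gamma_k$. We compute
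\[
|W|^2=\frac{16}{3r^2}-\frac2r\la\gamma_\nu\psi,\sigma\ra+|\sigma|^2\qquad\text{and}\qquad\zeta_k=-\frac2r\nu^k+\frac34\la\gamma_k\psi,\sigma\ra.
\]
The terms linear in $\sigma$ cancel in $|\zeta|^2-\frac32|W|^2$, which is therefore at most $-4r^{-2}$.

By Lemma~\ref{rank}, this estimate holds almost everywhere. The right-hand side of~\eqref{sharp} is at most $\frac32\mu_i$, so Fatou's lemma yields
\[
\Delta v\le-4r^{-2}-\tfrac3{16}\delta\tau
\]
in the sense of distributions. Now $\Delta\log r^2=4r^{-2}$. Thus the average $F(s)$ of $v+\log r^2$ over $\{r=e^s\}$ satisfies $F''+2F'\le-2\epsilon$ for a constant $\epsilon>0$. In other words, $e^{2s}(F'+\epsilon)$ is non-increasing. By the energy bound, $F'$ stays bounded along some sequence $s\to-\infty$, and hence $F'\le-\epsilon$ everywhere. So the average of $v+\log r^2$ over $A_1$ is larger than that over $A_2$. This contradicts~\eqref{decay}.
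\end{proof}

\section{Global maxima}\label{sec_glob}

We can now follow the path described in the introduction. Recall that minimal spheres exist~\cite{SU81}, so $\alpha_T>0$. The Gauss--Bonnet formula shows that $\alpha_\theta\le\max\sec_\theta$ for any metric $\theta$.

\begin{proof}[Proof of the main theorem]
For a constant $\Lambda>0$, define
\[
\theta_s=\Lambda T+(1-s)\Ric(T)\quad\text{for }0\le s\le1,\qquad\theta_s=\frac\Lambda sT\quad\text{for }s\ge1.
\]
Take $\Lambda$ so large that $\Ric(T)<\Lambda T$ and that, for $s\le1$, the metrics $\theta_s$ have positive complex sectional curvature and $\sec\le1$. By Lemma~\ref{pic}, $T$ is strictly admissible. Proposition~\ref{lower} then gives $c_T<\Lambda$.

The metric $\Lambda T$ solves $\Ric(g)+g=\theta_0$. Let $[0,s_*)$ be the largest interval on which $\Ric(g)+g=\theta_s$ has a strictly admissible solution. By Proposition~\ref{open}, $s_*>0$, and if $s_*$ is finite, there is no such solution at $s_*$. For $1\le s<s_*$, Proposition~\ref{lower} and either of our hypotheses imply that $\Lambda/s\ge\alpha_T$. Thus $s_*$ is finite. Whether $s_*\le1$ or $s_*>1$, the metric $\theta_{s_*}$ has no minimal sphere of area less than $4\pi$.

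Take solutions for $s_j\to s_*$ and rescale them so that $\min\mu=1$. Proposition~\ref{compact} produces an admissible metric $g$ with $\Ric(g)+\kappa g=\theta_{s_*}$. It is strictly admissible by Proposition~\ref{mp}. If $\kappa>0$, then $\kappa g$ is a solution at $s_*$, which is impossible. Hence $\Ric(g)=\theta_{s_*}$.

Since $c_T<\Lambda$, we must have $s_*>1$, so $\Ric(g)=cT$ with $c=\Lambda/s_*$. Then $c\le c_T$ by definition and $c\ge c_T$ by Proposition~\ref{lower}. Finally, any metric $h$ attaining $c_T$ satisfies $S(h)\ge\tr_h\Ric(g)$. By Proposition~\ref{dirac}, it is a multiple of $g$.
\end{proof}

By uniqueness, the solution of unit volume is invariant under all isometries of $T$. In particular, it descends to quotients of $(M,T)$.

\section{Examples}\label{sec_ex}

We now prove the corollary. Passing to the universal cover, we may assume that $M$ is simply connected. Strict $1/4$-pinching implies positive complex sectional curvature~\cite{He91}. So it suffices to check that $c_T\ge\alpha_T$ in each case. All geometric quantities in this section refer to $T$, and $\mathsf V$ is its volume.

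\subsection{Bounds on the scalar curvature and the volume}
Taking $g=T$ gives $c_T\ge\frac14\min S$. Since $\alpha_T\le\max\sec$, this settles case~(c).

Suppose that $\sec\ge1$. By the Heintze--Karcher inequality~\cite{HK78}, the normal exponential map of a minimal sphere has Jacobian at most $\cos^2t\sin t$ in polar coordinates, up to the cut distance, which is at most $\pi/2$. Branch points contribute a null set, as the tangent plane extends continuously across them. Therefore
\begin{equation}\label{HK}
\mathsf V\le\tfrac{2\pi}3a_T.
\end{equation}
Equivalently, $\alpha_T\le\vol(\Sph^4)/\mathsf V$. Since $c_T\ge3$, case~(b) follows.

\begin{example*}
Take a long cylinder $\Sph^3\times[0,\ell]$ capped by two unit hemispheres, and smooth it to a rotationally symmetric metric with positive curvature operator, $\sec\le\frac98$ and $S\ge5$. Every metric $C^2$-close to the result satisfies~(c). The ratio $\min\sec/\max\sec$ tends to zero as $\ell\to\infty$.
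\end{example*}

\subsection{Quarter-pinched metrics}
Assume that $1\le\sec\le4$. Write the curvature operator in blocks with respect to $\Lambda^+\oplus\Lambda^-$, with diagonal blocks $s+W^\pm$, off-diagonal block $B$, and $s=S/12$. Put
\[
\sigma=6s^2-2|B|^2=\tfrac1{24}S^2-\tfrac12|\Ric^\circ|^2\qquad\text{and}\qquad|W|^2=|W^+|^2+|W^-|^2.
\]
The Chern--Gauss--Bonnet formula says that $\int(\sigma+|W|^2)=16\pi^2$.

Let $\lambda$ be the lowest eigenvalue of $-6\Delta+S$ and $\mathcal Y>0$ the Yamabe constant. Using the first eigenfunction as a conformal factor, we get $4c_T\ge\lambda\ge\mathcal Y\,\mathsf V^{-1/2}$. The integral $\int\sigma$ is conformally invariant. Evaluating it on a Yamabe metric, as in~\cite{Gu94}, gives $\mathcal Y^2\ge24\int\sigma$. Thus
\begin{equation}\label{yam}
c_T^2\,\mathsf V\ge\tfrac32\int\sigma.
\end{equation}

We claim that $13\sigma\ge72+5|W|^2$. Set $L=s-1\ge0$, and let $w_i^\pm$ be the eigenvalues of $W^\pm$ in increasing order. Each $k_i=s+\frac12(w_i^++w_i^-)$ is an average of two sectional curvatures. So these three numbers lie in $[1,4]$ and have mean $s$. Since $\sum w_i^+w_i^-\ge0$,
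\[
|W|^2\le4\sum(k_i-s)^2\le24\min\{L^2,1\}.
\]
In bases adapted to the singular values $b_i$ of $B$, we find sectional curvatures $k_i'\pm b_i$, where the $k_i'$ also have mean $s$. Hence $b_i\le\frac32$ and $\sum b_i\le3L$, so that $|B|^2\le\frac92L$. It follows that
\[
13\sigma-72\ge6+39L+78L^2\ge120\min\{L^2,1\},
\]
which proves the claim.

Rewrite the claim as $\sigma\ge4+\frac5{18}(\sigma+|W|^2)$ and integrate. Together with~\eqref{yam} and~\eqref{HK}, this yields
\[
c_T^2\ge6+\frac{20\pi^2}{3\mathsf V}\ge6+\frac{10\pi}{a_T}.
\]
Finally, $a_T\ge\pi$ because $\sec\le4$. Therefore $c_T^2a_T^2\ge6a_T^2+10\pi a_T\ge16\pi^2$, i.e., $c_T\ge\alpha_T$. This proves case~(a).

\end{document}
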